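# Irreducibility of Jacobi polynomials with rational parameters, and the kernel of the shifted Funk–Radon transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\alpha,\beta>-1$ be rational. We prove that, outside the four Chebyshev cases, the Jacobi polynomial $P_m^{(\alpha,\beta)}$ is irreducible over $\mathbb Q$ for all large $m$, apart from an explicit linear factor. This factor occurs only for $\alpha=\beta$ and in one sporadic family, $\{\alpha,\beta\}=\{3/2,5/2\}$. We deduce a complete list of the shifted Funk–Radon transforms with infinite-dimensional kernel. The list contains two sporadic examples on $S^{11}$. Outside two elementary cases, for all but finitely many shifts, the kernel is zero or a single space of spherical harmonics, and it is zero if the shift is a rational multiple of $\pi$.

## 1. Introduction

Let $1\le k\le n-1$ and $0<t<\pi/2$. The shifted Funk–Radon transform $R_t$ averages a function on $S^n$ over the points at distance $t$ from a $k$-dimensional great subsphere. Let $\mathcal N_t$ be its kernel in $L^1_{\rm even}(S^n)$, and let $\mathcal H_j$ be the space of spherical harmonics of degree $j$.

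Rubin [R, Theorem 1.1 and its proof] showed that $\mathcal N_t$ consists of the functions whose harmonic expansion involves only those $\mathcal H_{2m}$ for which

$$P_m^{(\alpha,\beta)}(\cos2t)=0,\qquad \alpha=\tfrac{n-k}2-1,\quad \beta=\tfrac{k-1}2. \tag{1.1}$$

As he remarks, this only reformulates the injectivity problem. It does not decide particular shifts, such as rational multiples of $\pi$, and it does not say how large the kernel can be. These are arithmetic questions. On $S^2$ they lead to Stieltjes' conjectures of 1890 on the common zeros and irreducibility of Legendre polynomials.

### Previous results

* Deng [D1, D2] recently proved both of Stieltjes' conjectures, that is, the case $\alpha=\beta=0$. Independently, Kadets and Mangoubi [KM] proved that a nonzero number is a zero of only finitely many Legendre polynomials.
* Nguyen-Dang [ND] proved irreducibility in large degree, up to the factor $x$, for nonnegative integers $\alpha,\beta$ and for the pairs $(\pm\frac12,r)$ with $r\in\mathbb Z_{\ge0}$. He treated $(\pm\frac13,\pm\frac12)$ in every degree and determined Galois groups.
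* For general rational parameters, [ND, Theorem 1.6] gives an irreducible factor of degree $m-O_A(m/\log^A m)$, provided the denominator of $\alpha+\beta$ is even and at least as large as those of $\alpha$ and $\beta$. Eventual irreducibility is left open there, even under this condition.
* The pairs $(\frac32,\pm\frac12)$ correspond to Gutkin's equation $\tan\nu t=\nu\tan t$. Borisov, Filaseta, Lam and Trifonov [BFLT] proved the conjectured irreducibility for a set of $\nu$ of density one.

### New results

Write $P_m=P_m^{(\alpha,\beta)}$ and put

$$L_m(x)=\begin{cases}x&\text{if }\alpha=\beta\text{ and }m\text{ is odd},\\ 2x+1&\text{if }(\alpha,\beta)=(\frac52,\frac32)\text{ and }m\equiv2\pmod3,\\ 2x-1&\text{if }(\alpha,\beta)=(\frac32,\frac52)\text{ and }m\equiv2\pmod3,\\ 1&\text{otherwise.}\end{cases}$$

**Theorem 1.** *Let $\alpha,\beta>-1$ be rational and not both in $\{-\frac12,\frac12\}$. Then $L_m$ divides $P_m$. There is $m_0=m_0(\alpha,\beta)$ such that, for every $m\ge m_0$, the polynomial $P_m/L_m$ is irreducible over $\mathbb Q$ and has no zero of the form $\cos\pi r$ with $r\in\mathbb Q$.*

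The excluded pairs give Chebyshev polynomials, for which the conclusion is false. Small degrees must also be excluded: for example, $P_2^{(4,1)}=3x(3x+2)$ [ND]. We do not compute $m_0$.

**Corollary 2.** *Under the same hypotheses, a number that is not a zero of any $L_m$ is a zero of at most one $P_m$ with $m\ge m_0$. In particular, only finitely many numbers are zeros of two different $P_m$.*

*Proof.* If $m,m'\ge m_0$ and $P_m/L_m$, $P_{m'}/L_{m'}$ share a zero, they have the same degree, so $|m-m'|\le1$. Consecutive orthogonal polynomials have no common zero. ∎

**Theorem 3.** *Let $1\le k\le n-1$ and $(n,k)\ne(3,2),(5,2)$.*

*(a) The kernel $\mathcal N_t$ is infinite-dimensional exactly in the following cases:*

$$n=2k+1,\ t=\tfrac\pi4;\qquad (n,k,t)=(11,4,\tfrac\pi3);\qquad (n,k,t)=(11,6,\tfrac\pi6).$$

*For every other $t$, each even integrable solution of $R_tf=0$ is a polynomial.*

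*(b) There is a finite set $E_{n,k}$ such that, for $t\notin E_{n,k}$, either $R_t$ is injective or $\mathcal N_t=\mathcal H_{2m}$ for a single $m$. In the second case $t/\pi$ is irrational and $\cos2t$ is algebraic of degree $m$ or $m-1$.*

*(c) If $t_1,t_2\notin E_{n,k}$ and $\cos 2t_1,\cos 2t_2$ are not conjugate algebraic numbers, then $R_{t_1}f$ and $R_{t_2}f$ determine the even function $f$.*

*Proof.* The excluded $(n,k)$ are exactly those for which (1.1) gives Chebyshev parameters. Let $E_{n,k}$ consist of the $t$ for which $\cos2t$ is a zero of some $L_m$, or of some $P_m$ with $m<m_0$. All three assertions now follow from (1.1), Theorem 1 and Corollary 2. ∎

In particular, $R_t$ is injective for all but finitely many rational multiples of $\pi$. For $(n,k)=(3,2)$ and $(5,2)$, condition (1.1) reads $\cos(2m+1)t=0$ and $\sin(2m+2)t=0$ respectively. There every nonzero kernel is infinite-dimensional.

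Theorem 1 also proves Gutkin's irreducibility conjecture for all large $\nu$; see the end of §6.

### Method

Suppose first that $\alpha,\beta$ are not both in $\frac12+\mathbb Z$. In §§3–4 we show that all zeros of $P_m$ outside a fixed finite set are conjugate. As in [D2, ND], we compare real and $p$-adic sizes of root differences. We use the adelic energy of a signed measure of mass zero, a tool from equidistribution theory [FR], in place of a resultant. The main terms then cancel for all parameters.

In §5 we treat the finite set. We use congruences of Dwork's type [Dw] and an auxiliary polynomial in the style of Perelli and Zannier [PZ].

When $\alpha,\beta\in\frac12+\mathbb Z$, the ramification used in §4 is absent. Section 6 treats this case by a discriminant estimate, using Newton polygons at primes dividing a few neighbouring integers, as in [BFLT].

## 2. Preliminaries

Fix $\alpha,\beta$ as in Theorem 1. Put $s=\alpha+\beta$, and let $N\ge2$ be a common denominator of $\alpha,\beta$. Throughout, $m$ is large. Unless stated otherwise, constants $C$ and implied constants depend only on $\alpha,\beta$. We write $v=v_p$ for the valuation on $\mathbb C_p$ with $v(p)=1$, and $h$ for the absolute logarithmic Weil height.

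Let $f_m(y)$ be the monic multiple of $P_m(1-2y)$, so that $y=\sin^2t$ corresponds to $x=\cos 2t$. Its zeros are simple and lie in $(0,1)$. Let $\mu$ be integration against the probability measure proportional to $y^\alpha(1-y)^\beta dy$. Its moments are rational, so $\mu$ extends to polynomials over $\mathbb C_p$. The following formulas are classical [Sz, Chapters III–IV]:

$$f_m(y)=\sum_{j=0}^m(-1)^j\binom mj\frac{(m+\alpha+1-j)_j}{(2m+s+1-j)_j}y^{m-j}=f_m(0)\,{}_2F_1(-m,m+s+1;\alpha+1;y), \tag{2.1}$$

$$f_m^{(j+2)}+\Big(\frac{\alpha+1+j}{y}-\frac{\beta+1+j}{1-y}\Big)f_m^{(j+1)}+\frac{(m-j)(m+j+s+1)}{y(1-y)}f_m^{(j)}=0, \tag{2.2}$$

$$\mu\big(y^i(1-y)^j\big)=\frac{(\alpha+1)_i(\beta+1)_j}{(s+2)_{i+j}},\qquad \eta_m:=\mu(f_m^2)=\frac{m!\,(\alpha+1)_m(\beta+1)_m}{(m+s+1)_m(s+2)_{2m}}, \tag{2.3}$$

$$y(1-y)f_m'=m\Big(\frac{m+\beta}{2m+s}-y\Big)f_m+\frac{m(m+\alpha)(m+\beta)(m+s)}{(2m+s)^2(2m+s-1)}f_{m-1}. \tag{2.4}$$

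The Christoffel–Darboux kernel

$$K_m(y,z)=\sum_{j<m}\frac{f_j(y)f_j(z)}{\eta_j}=\frac{f_m(z)f_{m-1}(y)-f_{m-1}(z)f_m(y)}{\eta_{m-1}(z-y)} \tag{2.5}$$

satisfies $\mu_z(K_m(y,z)q(z))=q(y)$ whenever $\deg q<m$.

On $[0,1]$ we have $|f_m|,|f_m'|\le4^{-m}m^C$ [Sz, Theorem 7.32.1]. Also $\eta_m=16^{-m}m^{O(1)}$, and $K_m(y,y)\ge1$ gives $f_m'f_{m-1}-f_{m-1}'f_m\ge\eta_{m-1}$. Hence, uniformly on $[0,1]$,

$$\max(|f_m|,|f_m'|)=4^{-m}m^{O(1)},\qquad \max(|f_m|,|f_{m-1}|)=4^{-m}m^{O(1)}. \tag{2.6}$$

### Rational angles

Put $A=\alpha^2-\frac14$ and $B=\beta^2-\frac14$, so $(A,B)\neq(0,0)$. Put

$$\nu=2m+s+1,\qquad \omega_m=\nu t-(\alpha+\tfrac12)\tfrac\pi2,\qquad X=\frac{1-\mathrm i\cot t}2,\qquad Y=\frac{1+\mathrm i\tan t}2,$$

$$H_d=\sum_{i+j=d}\frac{a_ib_j}{i!\,j!}X^iY^j,\qquad a_i=\prod_{l=0}^{i-1}\big(l(l+1)-A\big),\qquad b_j=\prod_{l=0}^{j-1}\big(l(l+1)-B\big).$$

Hahn's expansion [DLMF, §18.15(i)] states that, for fixed $t\in(0,\pi/2)$, there are factors $c_m(t)>0$ such that for every $M$

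$$c_m(t)P_m(\cos2t)=\operatorname{Re}\Big(e^{\mathrm i\omega_m}\sum_{d<M}\frac{H_d}{(\nu+1)_d}\Big)+O_{t,M}(m^{-M}). \tag{2.7}$$

**Lemma 2.1.** *Fix $t\in(0,\pi/2)\cap\pi\mathbb Q$. For all sufficiently large $m$, $P_m(\cos2t)=0$ implies $L_m(\cos2t)=0$.*

*Proof.* We may assume that $P_m(\cos 2t)=0$ for infinitely many $m$. The phase $\omega_m$ takes finitely many values modulo $2\pi$. So (2.7) forces $\cos\omega_m=0$ for all large such $m$, and then $\operatorname{Im}H_d=0$ for every $d$.

For $d=1$ this says $A\cot t=B\tan t$. Thus $AB\ne0$ and $\cos2t$ is rational, so $t\in\{\frac\pi6,\frac\pi4,\frac\pi3\}$.

If $t=\pi/4$, then $\alpha=\pm\beta$, and $\cos\omega_m=0$ means that $m+(\beta-\alpha)/2$ is an odd integer. If $\alpha=-\beta$, this forces $\alpha\in\mathbb Z\cap(-1,1)$. In either case $\alpha=\beta$ and $m$ is odd.

If $t=\pi/3$, then $A=3B$, $X=e^{-\mathrm i\pi/6}/\sqrt3$ and $Y=e^{\mathrm i\pi/3}$. Direct substitution gives

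$$\operatorname{Im}H_1=\operatorname{Im}H_2=0,\qquad \operatorname{Im}H_3=-\frac{a_3}{18\sqrt3}+\frac{a_1b_2}{2\sqrt3}=-\frac{B(B-2)}{\sqrt3}. \tag{2.8}$$

Hence $(A,B)=(6,2)$, that is, $(\alpha,\beta)=(\frac52,\frac32)$. Now $\cos\omega_m=0$ means $m\equiv2\pmod 3$. The case $t=\pi/6$ follows by interchanging $\alpha$ and $\beta$. ∎

## 3. Estimates at the finite places

In this section $|\cdot|=|\cdot|_p$.

**Lemma 3.1.** *There are a constant $C_0>N$ and, for each prime $p$, a point $y_p\in\mathbb C_p$ and a radius $\rho_p>0$, with $(y_p,\rho_p)=(0,1)$ for $p\nmid N$, such that*

$$\log\max(|f_m(y)|,|f_{m-1}(y)|)=m\log\max(\rho_p,|y-y_p|)+O(\log m)$$

*uniformly in $p$ and $y\in\mathbb C_p$. The error is zero for $p>C_0m$.*

*Proof.* Write $\rho=\rho_p$, and use the multiplicative norm $\|\sum e_j(y-y_p)^j\|=\max|e_j|\rho^j$. We shall arrange that

$$|\mu((y-y_p)^j)|\le m^C\rho^j\ \ (j\le2m),\qquad \|f_m\|\le m^C\rho^m,\qquad |\eta_m|\ge m^{-C}\rho^{2m}, \tag{3.1}$$

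with $C=0$ when $p>C_0m$.

These bounds imply the lemma. Put $\Lambda=\max(\rho,|y-y_p|)$ and $M=\max(|f_m(y)|,|f_{m-1}(y)|)$. The second bound gives $M\le m^C\Lambda^m$. By (2.5),

$$\|K_m(y,\cdot)\|\le m^CM\rho^{-m}/\Lambda.$$

Applying the reproducing property to $1$ and to $(z-y_p)^{m-1}$ gives $(\Lambda/\rho)^{m-1}\le m^C\|K_m(y,\cdot)\|$. Hence $M\ge m^{-C}\Lambda^m$.

To prove (3.1), put $\varpi=p^{-1/(p-1)}$. Let $r(a)=|a|$ if $|a|>1$, and $r(a)=\varpi$ otherwise. Counting multiples of powers of $p$ gives

$$|(a)_j|=r(a)^jm^{O(1)} \tag{3.2}$$

whenever $a\in\frac1N\mathbb Z$ is positive and $a,j,p=O(m)$. For $p\nmid N$ with $p\le C_0m$, (3.1) follows from (2.1), (2.3) and (3.2). For $p>C_0m$, with $C_0$ large, all the rising factorials in (2.1) and (2.3) that occur here are units.

Now let $p\mid N$. Define

$$R^2=\frac{\varpi\, r(s)}{r(\alpha)r(\beta)},\qquad \rho=\frac{\varpi}{r(s)R}.$$

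The third bound in (3.1) follows from (3.2). For the other two, put $E_y^{a,b}(w)=(1+(1-y)w)^a(1-yw)^b$. We have

$$\frac{f_m^{(j)}(y)}{j!}=\pm\binom mj\frac{(m-j)!}{(m+j+s+1)_{m-j}}\,[w^{m-j}]E_y^{m+\alpha,m+\beta},$$

$$\mu_z((y-z)^j)=\frac{j!}{(s+2)_j}\,[w^j]E_y^{-\alpha-1,-\beta-1}.$$

The first is the binomial-sum formula for $P_{m-j}^{(\alpha+j,\beta+j)}$. The second follows from (2.3) on writing $y-z=y(1-z)-(1-y)z$.

Let $\mathcal G_R$ be the multiplicative group of formal series $1+\sum_{j\geq1} e_jw^j$ with $|e_j|\le R^{-j}$. It contains $\exp(cw^j)$ whenever $|c|R^j\le\varpi$. By (3.2) and the last two formulas, it suffices to find $y_p$ with

$$1+(1-y_p)w,\quad 1-y_pw,\quad E_{y_p}^{\alpha,\beta}\ \in\ \mathcal G_R. \tag{3.3}$$

If $|\alpha|\le1$ or $|s|\le1$, then $R=\varpi/r(\alpha)\le1$, and $y_p=0$ works. If $|\beta|\le1$, then $R=1$, and $y_p=1$ works.

Suppose finally that $\min(|\alpha|,|\beta|,|s|)=p^e$ with $e\ge1$. Put $y_0=\alpha/s$. Let $\tau$ be one of $y_0,1-y_0$ of least absolute value, and let $U$ be the larger of the two absolute values. Put

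$$\kappa=-\frac{s\tau^2}{y_0(1-y_0)},\qquad \xi=UR.$$

The two largest of $|\alpha|,|\beta|,|s|$ are equal. It follows that $|\kappa|=p^e$ and $\xi^2=\varpi/|\kappa|$. Thus $\xi=p^{-\theta}$, where $\theta=\frac12(e+\frac1{p-1})\ge\frac p{2(p-1)}$.

We take $y_p=y_0+\tau Z_0$ with $|Z_0|<1$. The two linear factors in (3.3) then lie in $\mathcal G_R$, since $UR<1$. Set $Z=y_p(1-y_p)w/\tau$, which changes the radius $R$ to $\xi$. Logarithmic differentiation gives

$$E_{y_p}^{\alpha,\beta}=\exp\sum_{j\ge1}\frac{\ell_jZ^j}j,\qquad \sum_{j\ge1}\ell_jZ^{j-1}=\frac{\kappa(Z_0+Z)}{\big(1+\frac\tau{y_0}(Z_0+Z)\big)\big(1-\frac\tau{1-y_0}(Z_0+Z)\big)}.$$

So $\ell_j\in\kappa\mathbb Z_p[[Z_0]]$, and $\ell_1$ is $\kappa Z_0$ times a unit of this ring.

For $j\ne1,p$ we have $(j-2)\theta\ge v(j)$. This is clear if $p\nmid j$, and if $j\ge2p$ then $(j-2)\theta\ge j/2$. Hence $\exp(\ell_jZ^j/j)\in\mathcal G_\xi$ for these $j$. It remains to treat $\exp(\ell_1Z+\ell_pZ^p/p)$. We use the Artin–Hasse series $\mathrm{AH}(T)=\exp\sum_{i\ge0}T^{p^i}/p^i\in\mathbb Z_p[[T]]$.

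If $p$ is odd, Weierstrass preparation gives $|Z_0|<1$ with $\ell_1^p=\ell_p$. The remaining factor is then

$$\mathrm{AH}(\ell_1Z)\prod_{i\ge2}\exp\big(-(\ell_1Z)^{p^i}/p^i\big).$$

It lies in $\mathcal G_\xi$, because $v(\ell_1)+\theta\ge\theta-e/p\ge\frac13$ and $p^i/3-i\ge1$ for $i\ge2$.

If $p=2$, Weierstrass preparation gives $|Z_0|<1$ with $\ell_1^2=\mathrm i\ell_2$, where $\mathrm i^2=-1$. Put $c=\ell_1/(\mathrm i-1)$. Then $c^2=-\ell_2/2$, so $|c|\xi\le1$. The remaining factor is $\mathrm{AH}(\mathrm icZ)/\mathrm{AH}(cZ)\in\mathcal G_\xi$. ∎

Write $v^+=\max(v,0)$. Part (b) of the next lemma is close to the root-distance bounds in [D2, ND].

**Lemma 3.2.** *Let $y$ be a zero of $f_m$ in $\mathbb C_p$, and let $y'$ run over the other zeros.*

*(a) For every $p$, we have $v(y-y')\le C/p$.*

*(b) For $p\nmid N$, we have $\log p\sum_{y'}v^+(y-y')\le C\log m$. The sum is zero for $p>C_0m$.*

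*Proof.* (a) The $j$th coefficient of the hypergeometric series in (2.1) is an integer divided by $\prod_{l=1}^j(N\alpha+Nl)$. Its valuation is therefore at least $-Cj/p$. Hence $v(y)\le C/p$, and by symmetry $v(1-y)\le C/p$.

By (2.2) and induction, using $v(j!)\le(j-1)/(p-1)$,

$$v\big(f_m^{(j)}(y)/j!\big)\ge v(f_m'(y))-C(j-1)/p.$$

So the linear term of $f_m(y+w)$ dominates when $v(w)>C/p$.

(b) Lemma 3.1 and (2.4) give $|f_m'(y)|\ge m^{-C}\max(1,|y|)^{m-2}$. Also

$$\prod_{y'}\max(1,|y-y'|)\le\max(1,|y|)^{m-2}\|f_m\|\le m^C\max(1,|y|)^{m-2}.$$

Divide the second inequality by the first. For $p>C_0m$ both hold with $C=0$, after enlarging $C_0$ if necessary. ∎

## 4. One large irreducible factor

In §§4–5 we assume that $\alpha,\beta$ are **not both in $\frac12+\mathbb Z$**.

There is $u_0\in(0,1)$ with $2u_0+s\in\mathbb Z$ and $u_0+\alpha\notin\mathbb Z$. Indeed, the two solutions of $2u+s\equiv0$ in $\mathbb R/\mathbb Z$ differ by $\frac12$. If they were $0$ and $-\alpha$, then $\alpha$ and $\beta$ would both lie in $\frac12+\mathbb Z$.

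Fix $\epsilon_0>0$ such that $u_0$ and $u_0+\alpha$ are at distance more than $10\epsilon_0$ from $\mathbb Z$. For $l=0,1,2$ put

$$\mathcal P_l(m)=\{p\text{ prime}:\ p\equiv-1\ (\mathrm{mod}\ N),\ \ \epsilon_0<m/p-l-u_0<2\epsilon_0\}.$$

By the prime number theorem in progressions, there is $\eta>0$ such that, for large $m$,

$$\sum_{p\in\mathcal P_l(m)}\log p\ge\eta m. \tag{4.1}$$

**Lemma 4.1.** *For $p\in\mathcal P_0(m)$, the number $\tau$ of nonintegral zeros of $f_m$ in $\mathbb C_p$ satisfies $\tau\gg m$. These zeros have valuation $-1/\tau$ and are conjugate over $\mathbb Q_p$.*

*Proof.* Each $a\in\frac1N\mathbb Z$ is congruent modulo $p$ to the integer $a(p+1)$. Let $\tau-1$ be the least nonnegative residue of $2m+s$. Up to $O(1)$, it lies between $2\epsilon_0p$ and $4\epsilon_0p$. Both $m$ and the residue of $m+\alpha$ exceed $7\epsilon_0p$, and $m<p$.

By (2.1), the coefficient of $y^{m-j}$ has valuation $0$ for $j<\tau$, valuation $-1$ for $j=\tau$, and valuation at least $-1$ for $j>\tau$. The assertions follow from the Newton polygon. ∎

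**Proposition 4.2.** *There is a finite set $\Sigma$ such that, for large $m$, $f_m$ is the product of an irreducible polynomial and a polynomial whose zeros lie in $\Sigma$.*

*Proof.* Let $S$ be a Galois-stable set of zeros of $f_m$, of size $d$, where $1\le d\le m/2$. We first show that $d=O(1)$.

Put $\delta=d/m$ and $\chi=\mathbf 1_S-\delta$. This function on the zeros has sum zero. For each place $w$ of $\mathbb Q$, define

$$\mathcal E_w=-\sum_{y\ne y'}\chi(y)\chi(y')\log|y-y'|_w.$$

It is a fixed linear combination of the logarithms of $|\cdot|_w$ at three nonzero rational numbers, namely two discriminants and a resultant. The product formula gives

$$\sum_w\mathcal E_w=0. \tag{4.2}$$

*The real place.* We have

$$-\mathcal E_\infty=\sum_{y\ne y'\in S}\log|y-y'|-2\delta\sum_{y\in S}\log|f_m'(y)|+\delta^2\sum_{f_m(y)=0}\log|f_m'(y)|.$$

The monic Chebyshev polynomial of degree $j$ for $[0,1]$ is bounded there by $2\cdot4^{-j}$. Hadamard's inequality for the Vandermonde determinant therefore gives $\prod_{y\ne y'\in S}|y-y'|\le(4d)^d4^{-d(d-1)}$. By (2.6), the terms $d^2\log4$ cancel. Since $\delta\log m\ll\log2d$, we get

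$$\mathcal E_\infty\ge-Cd\log2d. \tag{4.3}$$

*The finite places.* For real $r$, partition the zeros into the classes $D$ of the equivalence relation $v(y-y')\ge r$. Because $\sum\chi=0$,

$$\frac{\mathcal E_p}{\log p}=\int_{-\infty}^0\sum_D\Big(\sum_{y\in D}\chi(y)\Big)^2dr+\int_0^\infty\sum_D\ \sum_{y\ne y'\in D}\chi(y)\chi(y')\,dr=:I_p^-+I_p^+.$$

Always $I_p^-\ge0$. Let $p\in\mathcal P_0(m)$. By Lemma 4.1, $\chi$ is constant on the $\tau$ nonintegral zeros, with absolute value at least $\delta$. For $-1/\tau<r<0$ the integral zeros form one class, whose $\chi$-sum has absolute value at least $\tau\delta$. Thus $I_p^-\ge\tau\delta^2$, and (4.1) gives

$$\sum_pI_p^-\log p\gg m^2\delta^2=d^2. \tag{4.4}$$

If a class $D$ has $b$ elements, of which $a$ lie in $S$, its contribution to the second integrand is

$$a(a-1)-2\delta a(b-1)+\delta^2b(b-1)=(a-\delta(b-1))^2-a+\delta^2(b-1).$$

This is at least $-a\min(1,2\delta(b-1))$. Hence

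$$I_p^+\ge-\sum_{y\in S}\min\Big(\max_{y'\ne y}v^+(y-y'),\ 2\delta\sum_{y'\ne y}v^+(y-y')\Big).$$

Lemma 3.2 now yields

$$\sum_pI_p^+\log p\ge-Cd\Big(1+\sum_{p\le1/\delta}\delta\log m+\sum_{1/\delta<p\le C_0m}\frac{\log p}p\Big)\ge-Cd\log2d. \tag{4.5}$$

Here the first sum is $O(\log m/\log(m/d))=O(\log2d)$ by Chebyshev's estimate, and the second is $O(\log 2d)$ by Mertens' estimate.

Together, (4.2)–(4.5) give $d^2\ll d\log2d$. So $d\le C_1$ for a constant $C_1$.

If no Galois orbit had more than $m/2$ elements, some union of orbits would have size in $(C_1,2C_1]$. This is impossible for large $m$. So one orbit contains all but at most $C_1$ zeros.

Finally, let $y$ be any zero of $f_m$. Apply the product formula to $f_{m-1}(y)\ne0$. By (2.6) and Lemma 3.1,

$$m\,h(y)\le Cm+C\sum_{p\le C_0m}\log m=O(m).$$

The zeros outside the large orbit therefore have bounded degree and bounded height. By Northcott's theorem they lie in a finite set. ∎

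## 5. Numbers that are zeros infinitely often

**Proposition 5.1.** *If $y=\sin^2t$ is a zero of infinitely many $f_m$, then $t/\pi\in\mathbb Q$.*

*Proof.* Constants may now depend on $y$. Put $K=\mathbb Q(y)$ and

$$\mathbf P_m=[f_m(y):f_m'(y)]\in\mathbb P^1(K).$$

All conjugates of $y$ lie in $(0,1)$.

**Step 1: reduction modulo primes comparable with $m$.** Fix $0<\epsilon<1/C_0$. Let $\epsilon\le m/p\le1/\epsilon$, with $m$ large in terms of $\epsilon$. Then $p\nmid N$, $p$ is unramified in $K$, and $y$ and $1-y$ are units at every prime $\mathfrak p\mid p$.

Put $a=-m$, $b=m+s+1$, $c=\alpha+1$, and

$$F(T)=\frac{f_m(T)}{f_m(0)}=\sum_j\gamma_jT^j,\qquad\gamma_j=\frac{(a)_j(b)_j}{(c)_j\,j!}.$$

For $\theta\in\{a,b,c\}$, let $\langle\theta\rangle\in[0,p-1]$ be the residue of $-\theta$, and put $\theta'=(\theta+\langle\theta\rangle)/p$. The numbers $a',b',c'$ lie in a finite subset of $\frac1N\mathbb Z$ depending only on $\epsilon$. Moreover $a'=-\lfloor m/p\rfloor$ and $b',c'>0$. Define the *type* of $(m,p)$ to be the triple $(a',b',c')$ together with the order relations among $\langle a\rangle,\langle b\rangle,\langle c\rangle$.

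For $0\le j\le\min(m,p-1)$ we have

$$v(\gamma_j)=\mathbf 1_{j>\langle a\rangle}+\mathbf 1_{j>\langle b\rangle}-\mathbf 1_{j>\langle c\rangle}.$$

Put $\theta_{[j]}=\theta'+\mathbf 1_{j>\langle\theta\rangle}$. Separating the multiples of $p$ in each rising factorial and using Wilson's theorem gives

$$\gamma_{j+pl}\in\gamma_j\frac{(a_{[j]})_l(b_{[j]})_l}{(c_{[j]})_l\,l!}\,(1+p\mathbb Z_p)\qquad(j+pl\le m). \tag{5.1}$$

The fractions here lie in a finite set. So we may assume that the nonzero ones are $p$-adic units.

Let $\lambda_1\le\lambda_2$ be $\langle a\rangle,\langle b\rangle$ in increasing order. The least valuation $e$ of the $\gamma_j$ with $j<p$ is attained exactly on the following intervals, which we call *blocks*.

| Case | $e$ | Blocks |
|---|---|---|
| $\langle c\rangle<\lambda_1$ | $-1$ | $[\langle c\rangle+1,\lambda_1]$ |
| $\lambda_1\le\langle c\rangle<\lambda_2$ | $0$ | $[0,\lambda_1]$ and $[\langle c\rangle+1,\lambda_2]$ |
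| $\lambda_2\le\langle c\rangle$ | $0$ | $[0,\lambda_1]$ |

In the middle case the second block is omitted if it lies beyond $m$; this is determined by the type.

For a block $I$, let $r_I\in\mathbb F_p[T]$ be the reduction of $p^{-e}\sum_{j\in I}\gamma_jT^j$. Let $G_I(T)={}_2F_1(a_{[j]},b_{[j]};c_{[j]};T)$, where $j\in I$. This is a polynomial determined by the type and the choice of block. By (5.1),

$$p^{-e}F(T)\equiv\sum_Ir_I(T)\,G_I(T)^p\pmod p. \tag{5.2}$$

There are finitely many $G_I$. So we may assume that every nonzero $G_I(y)$ or $G_I'(y)$ is a unit above $p$.

*The vectors $(r_I(y),r_I'(y))$ are linearly independent modulo $\mathfrak p$.* Each block starts at $0$ or $\langle c\rangle+1$ and ends at $\langle a\rangle$ or $\langle b\rangle$. The recurrence $(j+1)(j+c)\gamma_{j+1}=(j+a)(j+b)\gamma_j$ therefore shows that $r_I$ solves the hypergeometric equation modulo $p$. Since $r_I\neq0$ and $\deg r_I<p$, it has no multiple zero outside $\{0,1\}$. This settles the case of one block.

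With two blocks, the Wronskian of the $r_I$ has order exactly $\langle c\rangle$ at $0$ and degree less than $\langle c\rangle+p$. It satisfies a first-order equation that is regular outside $\{0,1\}$. Any zero outside $\{0,1\}$ would thus have multiplicity divisible by $p$, so there is none. This proves the independence.

*We have*

$$\min\big(v_{\mathfrak p}(F(y)),v_{\mathfrak p}(F'(y))\big)=\begin{cases}e+1&\text{if }G_I(y)=0\text{ for every block }I,\\ e&\text{otherwise.}\end{cases} \tag{5.3}$$

The second case, and the lower bound in the first, follow from (5.2) and the independence.

Suppose that all $G_I(y)$ vanish. These zeros are simple, by the hypergeometric equation. So (5.2) and the independence show that the reduction of $p^{-e}F$ vanishes at $y$ to order at most $p+1$. If the minimum in (5.3) were at least $e+2$, then by (2.2) all derivatives of $p^{-e}F$ at $y$ would be divisible by $p^2$. Its Taylor coefficients of order less than $2p$ would then be divisible by $p$, a contradiction. This proves (5.3).

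Finally, $f_m=F/\gamma_m$ and $v(\gamma_m)=v(\gamma_{\langle a\rangle})$. Hence $\min(v_{\mathfrak p}(f_m(y)),v_{\mathfrak p}(f_m'(y)))$ is bounded and depends only on the type.

**Step 2: $h(\mathbf P_m)=o(m)$.** Put $u=m/p$, and choose $0<q<N$ with $pq\equiv-1\pmod N$. Then $\langle a\rangle/p$ is the fractional part of $u$, and

$$\frac{\langle b\rangle}p\equiv-u-qs+O(1/p)\pmod1,\qquad \frac{\langle c\rangle}p=c'+O(1/p). \tag{5.4}$$

Here $c'$ is the element of $(0,1]$ congruent to $-q\alpha$ modulo $1$. Consequently, for large $m$, the type is constant when $p\bmod N$ is fixed and $u$ stays in a compact interval disjoint from $\frac1{2N}\mathbb Z$.

Write $h(\mathbf P_m)$ as the weighted sum over all places of $\log\max(|f_m(y)|,|f_m'(y)|)$. We split this sum into three parts.

* The contribution of the primes $\epsilon m\le p\le m/\epsilon$, divided by $m$, converges as $m\to\infty$. This follows from Step 1 and the prime number theorem in progressions.
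* The primes $p>m/\epsilon$ contribute zero, by Lemma 3.1 and (2.4).
* The real places and the primes $p<\epsilon m$ contribute a fixed multiple of $m$, plus an error $O(\sum_{p<\epsilon m}\log m)=O(\epsilon m)$. This follows from (2.6), Lemma 3.1 and (2.4).

Since $\epsilon$ is arbitrary, $h(\mathbf P_m)/m$ converges. But $\mathbf P_m=[0:1]$ infinitely often, so the limit is zero.

**Step 3: congruences.** Apply Step 1 with $\epsilon<\min(u_0,\frac13)$. Let $p\in\mathcal P_l(m)$, where $l\in\{0,1,2\}$. By (5.4), both $\langle a\rangle/p$ and $\langle b\rangle/p$ are within $3\epsilon_0$ of $u_0$, whereas $\langle c\rangle/p$ is not. So there is one block, and its polynomial is

$$G_l(T)={}_2F_1(-l,\,l+2u_0;\,c_0;\,T),$$

with $c_0>0$ independent of $l,m,p$.

We cannot have $G_1(y)=G_2(y)=0$. Indeed, put $b_0=1+2u_0$. If $G_1(y)=0$, then $y=c_0/b_0$, and since $y\ne1$,

$$G_2(y)=\frac{(b_0+2)(c_0-b_0)}{b_0^2(c_0+1)}\ne0.$$

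Fix $l\in\{1,2\}$ with $G_l(y)\ne0$. For $p\in\mathcal P_l(m)$ we have $p>m/3$ and $p\in\mathcal P_0(m-lp)$. The degrees $m$ and $m-lp$ have the same block, and by the coefficient recurrence their polynomials $r_I$ are proportional. Since $G_0=1$, (5.2) gives

$$\mathbf P_m\equiv\mathbf P_{m-lp}\pmod{\mathfrak p}\qquad\text{for all }p\in\mathcal P_l(m)\text{ and }\mathfrak p\mid p. \tag{5.5}$$

**Step 4: an algebraic relation.** Write $\mathbf P_m=[U_m:V_m]$ with $U_m,V_m\in\mathcal O_K$. By finiteness of the class number and the unit theorem, we may arrange that the ideal $(U_m,V_m)$ lies in a fixed finite set and that all conjugates of $U_m,V_m$ have modulus at most $e^{h(\mathbf P_m)+O(1)}=e^{o(m)}$.

Let $d=[K:\mathbb Q]$. Choose an integer $D>6d$ so large that

$$\sigma:=\frac{2d}D\Big(1+\log\frac{D}{2d}\Big)<\frac\eta3.$$

Let $L$ be a large multiple of $D$, and put $J=2dL/D$. Then $\binom mi\le e^{\sigma m}$ for $m\ge L$ and $i\le J$. Consider

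$$\Phi(T,U,V)=\sum_{i=0}^J\sum_{j=0}^D\phi_{ij}\binom TiU^jV^{D-j},\qquad\Phi_m=\Phi(m,U_m,V_m).$$

The conditions $\Phi_1=\dots=\Phi_L=0$ are $dL$ linear equations over $\mathbb Z$ in more than $2dL$ unknowns. Their coefficients have size at most $e^{(\sigma+o(1))L}$. Siegel's lemma gives a nonzero integer solution with $|\phi_{ij}|\le e^{(\sigma+o(1))L}$. If $L$ is large enough, all conjugates of $\Phi_m$ therefore have modulus less than $e^{3\sigma m}<e^{\eta m}$, for every $m\ge L$.

We claim that $\Phi_m=0$ for all $m\geq 1$. Let $m>L$, and assume this for smaller indices. For $p\in\mathcal P_l(m)$ we have $p>J$, so $\binom mi\equiv\binom{m-lp}i\pmod p$ for $i\le J$. By (5.5) and homogeneity, $\Phi_m$ is divisible by every $\mathfrak p\mid p$, hence by $p$. By (4.1), $\Phi_m$ is divisible by a rational integer that is at least $e^{\eta m}$. Thus $\Phi_m=0$.

**Step 5: conclusion.** The leading coefficient in $T$ of $\Phi(T,U,TV)$ is a nonzero binary form. It vanishes at every limit point of $[f_m(y):f_m'(y)/m]$ in $\mathbb P^1(\mathbb R)$. So there are only finitely many limit points.

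On the other hand, apply the leading term of (2.7) to $P_m$ and to its derivative, which is a multiple of $P_{m-1}^{(\alpha+1,\beta+1)}$. This is Darboux's formula [Sz, Theorem 8.21.8], and it gives

$$\Big[f_m(y):\frac{f_m'(y)}m\Big]=\Big[\cos\omega_m+o(1):-\frac{\sin\omega_m}{\sin t\cos t}+o(1)\Big].$$

If $t/\pi$ were irrational, these points would be dense. ∎

**Proof of Theorem 1 when $\alpha,\beta$ are not both in $\frac12+\mathbb Z$.** Here $L_m\mid P_m$ by parity. By Proposition 5.1 and Lemma 2.1, for large $m$ any element of the finite set $\Sigma$ that is a zero of $f_m$ corresponds to the zero of $L_m$. Proposition 4.2 then shows that $P_m/L_m$ is irreducible.

By Lemma 4.1, its zeros are nonintegral at some large odd prime. They are therefore not of the form $\cos\pi r$ with $r\in\mathbb Q$, since $2\cos\pi r$ is an algebraic integer. ∎

## 6. Half-integer parameters

Now let $\alpha,\beta\in\frac12+\mathbb Z$. Then $\nu=2m+s+1$ is an integer greater than $2m$. Put $z=e^{2\mathrm it}$, so that $X=z/(z-1)$ and $Y=z/(z+1)$.

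### 6.1 An exact formula

The sum $H(\nu,z)=\sum_dH_d/(\nu+1)_d$ is now finite. For the moment, regard $\nu$ as a complex variable. Comparing coefficients gives

$$X(1-X)H_{XX}+YH_{XY}+(\nu+1-2X)H_X+AH=0,$$

together with the symmetric equation in $Y$ and $B$. Multiply these by $X(1-X)$ and $Y(1-Y)$ respectively, and add. We have $X+Y=2XY$ and

$$z\frac{dX}{dz}=X(1-X)=\frac1{4\sin^2t},\qquad z\frac{dY}{dz}=Y(1-Y)=\frac1{4\cos^2t}.$$

It follows that $e^{\mathrm i\nu t}H$ solves

$$-\psi''+\Big(\frac A{\sin^2t}+\frac B{\cos^2t}\Big)\psi=\nu^2\psi. \tag{6.1}$$

As a rational function of $\nu$ over $\mathbb Q(z)$, $H$ tends to $1$ at infinity and is nonconstant, because $H_1\ne0$. Its poles are simple. They form a set $-\mathcal K$, where $\mathcal K$ consists of $g\ge1$ positive integers. Put

$$Q(\nu,z)=H(\nu,z)\prod_{\kappa\in\mathcal K}(\nu+\kappa),\qquad\Psi_\nu(t)=e^{\mathrm i\nu t}Q(\nu,z),\qquad \mathcal J=\{0\}\cup\mathcal K\cup(-\mathcal K).$$

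Then $Q$ is monic of degree $g$ in $\nu$, and $Q(\nu,0)=\prod(\nu+\kappa)$. For no value of $\nu$ does $Q(\nu,\cdot)$ vanish identically.

The Wronskian of $\Psi_\nu$ and $\Psi_{-\nu}$ is a constant rational function of $z$. Evaluating it at $z=0$ gives $-2\mathrm i\nu\prod(\kappa^2-\nu^2)$. So these two solutions are dependent exactly when $\nu\in\mathcal J$.

For nonintegral $\nu$, the solution $\Psi_\nu(-t)$ is proportional to $\Psi_{-\nu}(t)$, as one sees by translating $t$ by $\pi$. The ratio is a rational function of $\nu$ without zeros or poles. Hence

$$Q(\nu,1/z)=(-1)^gQ(-\nu,z). \tag{6.2}$$

For $j\in\mathcal J$, the function $z^jQ(j,z)/Q(-j,z)$ is a rational constant. By (6.2) it has modulus $1$ on the unit circle. Thus

$$z^jQ(j,z)=\pm Q(-j,z)\qquad(j\in\mathcal J). \tag{6.3}$$

Return to $\nu=2m+s+1$. The function $\sin^{\alpha+1/2}t\,\cos^{\beta+1/2}t\,P_m(\cos2t)$ solves (6.1) [Sz, §4.24] and has parity $(-1)^{\alpha+1/2}$. If $\nu\notin\mathcal J$, it is therefore a nonzero multiple of

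$$\Psi_\nu(t)+(-1)^{\alpha+1/2}\Psi_\nu(-t), \tag{6.4}$$

and hence of $\operatorname{Re}(e^{\mathrm i\omega_m}H)$.

For $(\alpha,\beta)=(\frac52,\frac32)$ we have $H_d=0$ for $d>3$. So $\mathcal K\subset\{1,2,3\}$, and (6.4) applies for every $m$. By (2.8), $H$ is real at $t=\pi/3$. Thus $P_m(-\frac12)=0$ whenever $m\equiv2\pmod3$. With symmetry and parity, this proves $L_m\mid P_m$ in all cases.

Put $\mathcal F(z)=z^mP_m((z+z^{-1})/2)$. Its $2m$ zeros are simple, lie on the unit circle, and differ from $\pm1$. For large $m$, (6.2) and (6.4) show that they satisfy

$$z^\nu Q(\nu,z)=\pm Q(-\nu,z),\qquad Q(\nu,z)\ne0, \tag{6.5}$$

with a fixed sign. The nonvanishing holds because the Wronskian is nonzero.

### 6.2 Roots of unity

**Lemma 6.1.** *For large $m$, every zero of $P_m$ of the form $\cos\pi r$ with $r\in\mathbb Q$ is a zero of $L_m$.*

*Proof.* Let $\zeta$ be a root of unity with $\mathcal F(\zeta)=0$. Then $\zeta$ and all its conjugates satisfy $\zeta^\nu H(\nu,\zeta)=\varepsilon H(\nu,1/\zeta)$, with a fixed sign $\varepsilon$.

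When $\nu|\zeta^2-1|$ is large, we have $H(\nu,\zeta^{\pm1})=1+O(1/(\nu|\zeta^2-1|))$. This gives

$$|(\zeta^\nu-\varepsilon)(\zeta^2-1)|\le C/\nu.$$

The same bound is trivial when $\nu|\zeta^2-1|$ is bounded. It holds for all conjugates of this algebraic integer, so $\zeta^\nu=\varepsilon$ for large $\nu$.

Thus $\zeta$ is a zero of $H(\nu,z)-H(\nu,1/z)\in\mathbb Q(z)$. This function has bounded degree. It is nonzero for large $\nu$, since $H_1(z)\not\equiv H_1(1/z)$. So $\zeta$ lies in a fixed finite set, and Lemma 2.1 applies. ∎

### 6.3 A lower bound for discriminants

**Lemma 6.2.** *Fix $b\ge1$ and nonzero $U_0,V_0\in\mathbb Z[z]$ of degree at most $b$. There is $C=C(b,U_0,V_0)$ with the following property. Let $n\ge1$, and let $U,V\in\mathbb Z[z]$ have degree at most $b$, with $U\equiv U_0$ and $V\equiv V_0\pmod n$. Let $G\in\mathbb Z[z]$ be a primitive irreducible factor, of degree $D\geq1$, of*

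$$F=(z^{2n}-1)U-nV.$$

*If $p^e\,\|\,n$ with $e\ge1$, then*

$$\frac{v_p(\operatorname{disc}G)}D\ge e-\sum_{l=1}^{e-1}\min\Big(1,\frac{Cn}{Dp^l}\Big)-\frac Cp-\frac CD.$$

*Proof.* Constants in this proof depend on $b,U_0,V_0$. Call $p$ *large* if $p>10b$ and $p$ divides neither the content of $U_0$ nor that of $V_0$. Only finitely many primes are not large; call them *small*. For small primes, any bounded quantity is $O(1/p)$.

Let $u$ be the valuation of the content of $U_0$. Put

$$e'=v(2n),\qquad n'=2n/p^{e'},\qquad \lambda_i=\frac1{p^{i-1}(p-1)}.$$

For large $p$ let $i_0=2$. For small $p$ fix $i_0>u+4$ with $b\lambda_{i_0}<1$; in this case we may assume $e>i_0$, as otherwise the lemma is trivial. In all cases $e>u$, so the content of $U$ also has valuation $u$.

We shall use the identity

$$UF'-U'F=n\,(2z^{2n-1}U^2-UV'+U'V). \tag{6.6}$$

Below, $\zeta$ runs over the $n'$th roots of unity in $\mathbb C_p$. Each field $\mathbb Q_p(\zeta)$ is unramified. Hence an algebraic $z$ with $0<\lambda=v(z-\zeta)<\infty$ has at least $1/\lambda$ conjugates on the circle $v(\,\cdot-\zeta)=\lambda$. For a polynomial $W=\sum W_l(z-\zeta)^l$, let $v_\lambda(W)=\min_l(v(W_l)+l\lambda)$ be its Gauss valuation on that circle.

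*Zeros of level $i\geq i_0$.* Let $i_0\le i\le e'$, and consider the circle $v(z-\zeta)=\lambda_i$. The polynomial $U$ has no zero there, since $1/\lambda_i>b$. Also $v_{\lambda_i}(U)\le u+b\lambda_i=O(1/p)$.

The polynomial $z^{2n}-1$ has exactly $1/\lambda_i$ zeros on this circle, and Gauss valuation $e'-i+\frac p{p-1}$. By the choice of $i_0$,

$$v_{\lambda_i}\big((z^{2n}-1)U\big)<e\le v_{\lambda_i}(nV).$$

So $F$ also has exactly $1/\lambda_i$ zeros on the circle, and $v_{\lambda_i}(F)\le e-i+1+O(1/p)$. These zeros are conjugate. We say that they have *level* $i$.

Suppose that one of them, $z$, is a zero of $G$. Then all of them are, so $v_{\lambda_i}(G)\ge1$ and $F/G$ has no zero on the circle. Hence

$$v((F/G)(z))=v_{\lambda_i}(F/G)\le e-i+O(1/p).$$

By (6.6), $v(F'(z))\ge e-O(1/p)$. Therefore

$$v(G'(z))\ge i-O(1/p). \tag{6.7}$$

*The remaining zeros.* Assign level $1$ to all other zeros of $G$. We claim that all but $O(1)$ of them are integral and satisfy (6.7) with $i=1$.

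Reducing $p^{-u}F$ modulo $p$ shows that all but at most $b$ zeros of $F$ satisfy $v(z-\zeta)>0$ for some $\zeta$. This proves the claim for small $p$, so let $p$ be large. If $0<\lambda=v(z-\zeta)\le2/p$, the conjugates of $z$ give

$$v(G'(z))\ge(1/\lambda-1)\lambda\ge1-2/p.$$

It remains to count the zeros with $v(z-\zeta)>2/p$. The Taylor coefficients of $F$ at $\zeta$ satisfy $v(F_0)\ge e$ and $v(F_l)\ge e-\lfloor\log_pl\rfloor$ for $l\ge1$.

Some $l\le2b+1$ has $v(F_l)=e$. Otherwise, (6.6) and the congruence $z^{2n}\equiv1\pmod{p,(z-\zeta)^p}$ would show that $2U^2-z(UV'-U'V)$ vanishes modulo $p$ to order at least $2b+1$ at $\zeta$. Its degree is at most $2b$, so we would get $(V/U)'=2/z$ in $\mathbb F_p(z)$. This is impossible, because a derivative has zero residue.

Let $l_0$ be the least such index. Then $l_0<p/2$. For $\lambda>2/p$ and $l>l_0$, the coefficient bounds give $v(F_l)+l\lambda>e+l_0\lambda$. So at most $l_0\le2b+1$ zeros satisfy $v(z-\zeta)>2/p$. Moreover, $l_0=0$ unless $V_0(\zeta)\equiv0\pmod p$, which happens for at most $b$ values of $\zeta$. The claim follows.

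*Summation.* For $1\le i<e$, the number of zeros of $G$ of level at most $i$ is at most

$$\deg F-n'\big(p^{e'}-p^{\max(i,i_0-1)}\big)\le Cnp^{i-e}.$$

So the average level of the zeros of $G$ is at least $e-\sum_{l=1}^{e-1}\min(1,Cn/(Dp^l))$.

Finally, the integral zeros of $G$ are the zeros of a monic factor $G_0\in\mathbb Z_p[z]$, and $G/G_0$ takes unit values at them. Hence

$$v(\operatorname{disc}G)\ge v(\operatorname{disc}G_0)=\sum_{z\text{ integral}}v(G'(z)).$$

Summing (6.7) proves the lemma. ∎

### 6.4 End of the proof of Theorem 1

Let $G\in\mathbb Z[z]$ be a primitive irreducible noncyclotomic factor of $\mathcal F$. Write its degree as $D=\delta\nu$, and let $a>0$ be its leading coefficient. We show that $\delta>\frac12$ for large $m$.

*Upper bound.* All zeros $z$ of $G$ have modulus $1$. So $\log a=Dh(z)$, and $a\ge2$ by Kronecker's theorem. Taking heights in (6.5) gives $\nu h(z)\le g\log\nu+O(1+h(z))$. Therefore

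$$\log2\le\log a\le(g+o(1))\,\delta\log\nu,\qquad\text{and so}\qquad \delta^{-1}\ll\log\nu. \tag{6.8}$$

Hadamard's inequality gives $|\operatorname{disc}G|\le a^{2D}D^D$. Hence

$$\frac1D\log|\operatorname{disc}G|\le(1+2g\delta+o(1))\log\nu. \tag{6.9}$$

*Lower bound.* Choose positive integers $c$ and $M\ge\max\mathcal K$ such that $\tilde Q=c(z^2-1)^MQ\in\mathbb Z[\nu,z]$. For $j\in\mathcal J$ put

$$n=\nu-j,\qquad U=z^{2M+2j}\tilde Q(\nu,z)^2,\qquad V=\frac{z^{2M}\tilde Q(-\nu,z)^2-U}{\nu-j}.$$

By (6.3), $V\in\mathbb Z[\nu,z]$. By (6.5), $G$ divides $(z^{2n}-1)U-nV$.

Let $U_0,V_0$ be the values of $U,V$ at $\nu=j$. Then $U_0\ne0$, and

$$\frac{V_0}{U_0}=-2\Big(\frac{\partial_\nu Q}Q(-j,z)+\frac{\partial_\nu Q}Q(j,z)\Big).$$

Recall that $Q(\nu,0)=\prod(\nu+\kappa)$. At $z=0$, the right side equals $-4\sum1/\kappa$ if $j=0$, and it has a pole if $j\ne0$. So $V_0\ne0$.

Thus Lemma 6.2 applies to each of the $2g+1$ integers $\nu-j$. Their pairwise greatest common divisors are bounded, so primes shared between them cost only $O(1)$. Also $\sum_{p\mid n}(\log p)/p=O(\log\log \nu)$, and $D\gg\nu/\log\nu$ by (6.8). Summing over primes gives

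$$\frac1D\log|\operatorname{disc}G|\ge(2g+1-o(1))\log\nu-\sum_{j\in\mathcal J}\mathcal L_j, \tag{6.10}$$

where

$$\mathcal L_j=\sum_{p^e\|\nu-j}\log p\sum_{l=1}^{e-1}\min\Big(1,\frac C{\delta p^l}\Big).$$

Suppose first that $\delta\le(\log\nu)^{-1/2}$. The terms with $l=1$ occur only when $p^2\mid\nu-j$, so they total at most $\frac12\log(\nu-j)$. For the other terms use $\min(1,x)\le x^{2/3}$. By (6.8) they total

$$O\Big(\delta^{-2/3}\sum_p\sum_{l\ge2}p^{-2l/3}\log p\Big)=O\big((\log\nu)^{2/3}\big).$$

Now (6.9) and (6.10) give $g+\frac12\le1+o(1)$. This is false for large $m$, since $g\ge1$.

Hence $\delta>(\log\nu)^{-1/2}$. Then $\mathcal L_j\ll\delta^{-1}\log\log\nu=o(\log\nu)$, and (6.9) and (6.10) give

$$2g+1\le1+2g\delta+o(1).$$

So $\delta>\frac12$ for large $m$.

Since $\deg\mathcal F<\nu$, the polynomial $\mathcal F$ has at most one noncyclotomic irreducible factor. By Lemma 6.1, its cyclotomic factors come from $L_m$. A nontrivial factorization of $P_m/L_m$ would produce two noncyclotomic factors of $\mathcal F$. Therefore $P_m/L_m$ is irreducible, and by Lemma 6.1 it has no zero $\cos\pi r$ with $r\in\mathbb Q$. This completes the proof of Theorem 1. ∎

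For $(\alpha,\beta)=(\frac32,\pm\frac12)$ we have $Q=\nu-\frac{z+1}{z-1}$. Formula (6.4) and the argument just given yield Gutkin's conjecture in large degree.

**Corollary 4.** *For every sufficiently large integer $\nu$, the polynomial*

$$(\nu-1)(z^{\nu+1}-1)-(\nu+1)(z^\nu-z)$$

*is an irreducible polynomial times $(z-1)^3$ if $\nu$ is even, and an irreducible polynomial times $(z-1)^3(z+1)$ if $\nu$ is odd.*
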